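# The diameter of a distance-regular graph is at most linear in its valency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that every distance-regular graph of valency $k\ge3$ has diameter at most $Ck$. This is optimal up to the value of $C$, and it gives a new and effective proof of the Bannai–Ito conjecture. The same method shows that $s\le Ck$ for every finite locally $s$-distance transitive graph of maximum valency $k\geq 3$.

## 1. Introduction

All graphs are finite, simple and connected. For vertices $x,y$, let $C(x,y)$ and $B(x,y)$ be the sets of neighbours of $y$ that are, respectively, closer to $x$ and further from $x$ than $y$ is.

Following Devillers, Giudici, Li and Praeger [10], a graph of diameter $D\ge s$ is *$s$-distance-regular* if $c_j=|C(x,y)|$ and $b_j=|B(x,y)|$ depend only on $j=d(x,y)$ whenever $j\le s$. It is then regular of valency $k=b_0$, and we put $a_j=k-b_j-c_j$. It is *distance-regular* if $s=D$. We write $h$ for the number of $j\in[1,s]$ with $(c_j,a_j,b_j)=(c_1,a_1,b_1)$. In a triangle-free graph with $h<s$, the girth is $2h+2$ or $2h+3$.

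**Theorem 1.** *There is an absolute constant $C$ such that every distance-regular graph of valency $k\ge3$ has diameter $D\le Ck$.*

The order of growth is best possible: hypercubes have $D=k$, and doubled Odd graphs have $D=2k-1$.

**Previous results.** Bannai and Ito [4, p. 237] conjectured in 1984 that $D$ is bounded by some function of $k$. This was known for distance-transitive graphs [7]. The conjecture was proved by Bang, Dubickas, Koolen and Moulton [1], whose theorem states no explicit bound.

The known general explicit bounds in terms of $k$ involve a second parameter. Ivanov [12] proved $D\le4^kh$, and Hiraki [11] proved $D\le k^2(h+1)$ for $h\geq2$. Bang, Hiraki and Koolen [2] proved $D=O(k^{1.441}\eta_1)$, where $\eta_1=|\{j:c_j=1\}|$.

Linear bounds were known under additional local hypotheses. Terwilliger [16] proved $D\le 2k/(a_1+2)$ when there is an induced quadrangle, and Chen [8] recently proved $D\le4k/(a_1+4)$ when $c_2>2$. To my knowledge, no polynomial bound in $k$ alone was known in general. See [6, 9] for background.

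Half of our proof is local, and gives the following.

**Theorem 2.** *There is an absolute constant $C$ such that every $s$-distance-regular graph of valency $k\ge3$ satisfies $s\le2h+Ck$.*

A graph of diameter at least $s$ is *locally $s$-distance transitive* [10] if the stabiliser of each vertex $v$ is transitive on the vertices at distance $j$ from $v$, for each $j\le s$. As observed in [10], hypercubes show that $s$ is unbounded. They are extremal up to a constant factor.

**Theorem 3.** *There is an absolute constant $C$ such that every locally $s$-distance transitive graph of maximum valency $k\ge3$ satisfies $s\le Ck$.*

**Method.** The triple $(c_j,a_j,b_j)$ takes at most $2k$ values, so a large diameter forces long runs of equal triples. A long run produces large vertex sets $U_0,W_0$ such that all distances between $U_0$ and $W_0$ are equal. A Moore-type argument bounds their size from below, and the resolvent of the adjacency matrix bounds it from above. This comparison (Proposition 3.1) is the main new ingredient.

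The comparison yields Theorem 2. It also shows that, if $h/k$ is large, almost all triples equal $(1,a_1,b_1)$ or $(b_1,a_1,1)$. A discriminant estimate then bounds $h$.

Theorems 1 and 2 use only textbook facts about distance-regular graphs. Theorem 3 also uses the theorems of Weiss and of van Bon and Stellmacher on arc transitivity. All constants implied by $O(\cdot)$ and $\gg$ are absolute and computable. I have not tried to optimise them.

## 2. Preliminaries

In Sections 2–4, $\Gamma$ is $s$-distance-regular with $s\ge3$ and $k\ge3$. It has $n$ vertices and adjacency matrix $A$. The usual arguments [6, §4.1] give
$$1=c_1\le\dots\le c_s,\qquad k>b_1\ge\dots\ge b_s,\qquad c_i\le b_j\quad(i+j\le s).$$

Put $q=b_1$. If $c_2=1$, each neighbourhood is a disjoint union of $\tau\ge2$ cliques of size $a_1+1$, so
$$k=\tau(a_1+1),\qquad q=(\tau-1)(a_1+1)\ge k/2. \tag{1}$$
Since also $q\ge c_2$, we always have $q\ge2$.

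A *run* is a maximal interval of integers in $[1,s]$ on which $(c_j,a_j,b_j)$ is constant. The first run $[1,h]$ is the *head*. The integer $b_j-c_j$ strictly decreases from each run to the next, so there are at most $2k$ runs. Put
$$M=\max\{j\le s:b_j\ge c_j\},\qquad\text{so that}\quad s\le2M+1. \tag{2}$$

### Combinatorial lemmas

The next three lemmas are essentially known. We include proofs because we need them for $s$-distance-regular graphs.

**Lemma 2.1.** *Let $u\sim u'$ and $y\sim y'$. Then*
$$d(u',y')-d(u',y)=d(u,y')-d(u,y)$$
*holds in each of the following cases:*

*(a) $d(u,y)$ and $d(u,y')$ are distinct members of one run;*

*(b) all four distances lie in one run.*

*Proof.* (a) Say $d(u,y')=d(u,y)+1$. Then $C(y,u)\subseteq C(y',u)$ and $B(y',u)\subseteq B(y,u)$. Both inclusions are equalities by counting, which gives the claim.

(b) Either the four distances are equal, or (a) applies after relabelling. ∎

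The following is a weak form of Ivanov's theorem [12].

**Lemma 2.2.** *If $[i,N]$ is a run other than the head, then $N\le4i$.*

*Proof.* Suppose $N>4i$. Take $x_0,y,z$ in this order on a geodesic, with $d(x_0,y)=i-1$ and $d(y,z)=2i$. Let $y'$ precede $y$ on this geodesic, and put $g(u)=d(u,y)-d(u,z)$.

We first find a vertex $x$ such that $d(x,y)=i$, $d(x,y')\le i$, $d(x,z)<3i$, and $x$ has a neighbour with smaller $g$.

- If $b_{i-1}>b_i$, take $x\in B(y,x_0)\setminus B(z,x_0)$.
- Otherwise $c_{i-1}<c_i$ and $B(y,x_0)=B(z,x_0)$. Take $x_1\in C(z,x_0)\setminus C(y,x_0)$. Then $d(x_1,y)=i-1$ and $x_0\in B(z,x_1)\setminus B(y,x_1)$. These last two sets have equal size, so we can take $x\in B(y,x_1)\setminus B(z,x_1)$.

If $g(u)<0$ and $d(u,z)\le s$, then $\sum_{u'\sim u}(g(u')-g(u))\ge0$, because $b_j-c_j$ is nonincreasing. So if such a $u$ has a neighbour with smaller $g$, it has one with larger $g$. Hence there is a path from $x$ along which $g$ strictly increases, stopping at the first vertex $w$ with $g(w)\ge0$. Along it $d(\cdot,y)$ does not decrease and $d(\cdot,z)$ does not increase, so $i\le d(\cdot,y)\le3i$.

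Continue along a geodesic from $w$ to $z$. Its vertices $u$ satisfy
$$2i+g(w)\le 2d(u,y)\le 2i+d(w,y)+d(w,z)\le8i.$$
We obtain a walk from $x$ to $z$ on which $i\le d(\cdot,y)\le4i$. The equality $d(\cdot,y')=d(\cdot,y)+1$ holds at $z$, so by Lemma 2.1(a) it holds at $x$. This contradicts $d(x,y')\le i$. ∎

**Lemma 2.3.** *If $b_e<2c_e$ for some $e\in[1,s]$, then $M\le9e$.*

*Proof.* We use two known inequalities (see [13, 9]):
$$c_t>c_{t-1}\ \Rightarrow\ c_t\ge c_e+c_{t-e}\quad(e<t\le s),$$
$$b_t>b_{t+1}\ \Rightarrow\ b_t\ge c_e+b_{t+e}\quad(1\le t\le s-e).$$
Both hold because an independent set in a regular bipartite graph of positive degree contains at most half of the vertices. Let $d(x,y)=t$.

For the first, join $x'\in C(y,x)$ to $y'\in C(x,y)$ when $d(x',y')>t-2$. This graph has degree $c_t-c_{t-1}$. If $d(x,z)=e$ and $d(z,y)=t-e$, then $C(z,x)\sqcup C(z,y)$ is independent.

For the second, join $x'\in B(y,x)$ to $y'\in B(x,y)$ when $d(x',y')<t+2$. The degree is $b_t-b_{t+1}$. If $d(z,x)=e$ and $d(z,y)=t+e$, then $C(z,x)\sqcup B(z,y)$ is independent.

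Now suppose $M>9e$. For $t\in[e,M]$ we have $c_e\le c_t\le b_t<2c_e$. The two inequalities therefore show that $[2e,M-e]$ lies in one run. This run is not the head, since $b_1\ge2c_1$. Lemma 2.2 gives $M-e\le8e$, a contradiction. ∎

### Distance polynomials

For $j\le s$, the distance-$j$ matrix is $A_j=v_j(A)$, where $v_0=1$, $v_1=x$, and
$$c_{j+1}v_{j+1}=(x-a_j)v_j-b_{j-1}v_{j-1}. \tag{3}$$
Let $J_T$ be the symmetric tridiagonal matrix indexed by $0,\dots,T-1$, with diagonal entries $a_j$ and off-diagonal entries $\sqrt{b_jc_{j+1}}$. For $T\le s$ we have $\det(xI-J_T)=c_1\cdots c_T\,v_T(x)$. As in [1], put
$$R_j=a_j+2\sqrt{b_jc_j}=k-\big(\sqrt{b_j}-\sqrt{c_j}\big)^2 .$$

**Lemma 2.4.**

*(a) If $2\le T\le \min(s,M+1)$, the zeros of $v_T$ lie in $[-k,R_{T-1}]$.*

*(b) If $l\geq1$, $b_l\ge2c_l$ and $b_j,c_j\in[c_l,b_l]$, then*
$$R_j-R_l\ge\tfrac17\big(b_l-c_l-|b_j-c_j|\big).$$

*Proof.* (a) The matrix $J_T$ is similar to the nonnegative tridiagonal matrix with rows $(c_j,a_j,b_j)$. Apply the latter to the vector $(\lambda^j)_j$, where $\lambda=\sqrt{c_{T-1}/b_{T-1}}\le1$. Coordinate $j$ is multiplied by at most
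$$k+c_j(\lambda^{-1}-1)-b_j(1-\lambda)\le R_{T-1}.$$
So the spectral radius is at most $R_{T-1}\le k$.

(b) Put $\sigma=\sqrt{b_l}-\sqrt{c_l}$ and $\sigma'=|\sqrt{b_j}-\sqrt{c_j}|$. Then $\sigma\ge\frac27\sqrt{b_l}$ and $\sigma-\sigma'\ge(b_l-c_l-|b_j-c_j|)/(2\sqrt{b_l})$. Now use $R_j-R_l\ge\sigma(\sigma-\sigma')$. ∎

For a complex number $z$ with $\operatorname{Im}z>0$, put $V_j=\max(|v_j(z)|,|v_{j-1}(z)|)$. We shall use
$$|v_{j+1}(z)|\le\frac{|z-a_j|+b_{j-1}}{c_{j+1}}\,V_j,\qquad |v_{T-1}(z)|\le\frac{k}{\operatorname{Im}z}\,|v_T(z)|. \tag{4}$$
The first follows from (3). The second holds because $v_{T-1}(z)/(c_Tv_T(z))$ is a diagonal entry of $(zI-J_T)^{-1}$. In particular, $V_{j+1}\le(4k/c_{j+1})V_j$ when $|z|\le2k$.

## 3. The rectangle inequality

Throughout this section, $r\ge1$ is an integer and $[i,i+2r]$ lies in a run with triple $(c,a,b)$. Put
$$\rho=a+2\sqrt{bc}\,\cos\frac{\pi}{r+1},\qquad\text{so that}\quad 0\le R_i-\rho\le\frac{\pi^2\sqrt{bc}}{r^2}. \tag{5}$$

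**Proposition 3.1.** *Let $1\le T\le s$, and suppose that $\rho$ exceeds every zero of $v_T$. Then for every $z$ with $|z|\le2k$ and $\operatorname{Im}z>0$,*
$$v_T(\rho)\le\Big(\frac kc\Big)^r\Big(\frac{3k}{\operatorname{Im}z}\Big)^2|v_{i+1}(z)|.$$

*Proof.* Put $j=i+1$, and let $\Omega$ be the set of ordered pairs of vertices at distance $j$.

*Step 1: $\Omega$ is partitioned into rectangles.* Fix $(u,w)\in\Omega$. Let $U$ be the component containing $u$ of the subgraph induced on $\{x:j\le d(x,w)<j+r\}$. Let $W$ be the component containing $w$ of the subgraph induced on $\{y:j\le d(u,y)<j+r\}$. We claim that
$$d(x,y)=d(x,w)+d(u,y)-j\qquad(x\in U,\ y\in W). \tag{6}$$

This is clear if $x=u$ or $y=w$. In general, take a path from $u$ to $x$ in $U$ and a path from $w$ to $y$ in $W$, and induct over the resulting grid. If (6) holds at three corners of a square, those three distances lie in $[j,j+2r-2]$. The fourth then lies in $[i,i+2r]$, and Lemma 2.1(b) gives (6) at the fourth corner.

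Let $U_0=\{x\in U:d(x,w)=j\}$ and $W_0=\{y\in W:d(u,y)=j\}$. By (6), $U_0\times W_0\subseteq\Omega$. Also by (6), the sets $U',W'$ built from any pair in $U_0\times W_0$ contain $U,W$, and $(u,w)\in U_0'\times W_0'$. By symmetry $U'=U$ and $W'=W$. Thus the rectangles $U_0\times W_0$ partition $\Omega$.

*Step 2: the rectangles are large.* Split $U$ into layers $U_l=\{x\in U:d(x,w)=j+l\}$, for $0\le l<r$. A vertex of $U_l$ has $c$, $a$, $b$ neighbours in $U_{l-1}$, $U_l$, $U_{l+1}$ respectively, whenever these indices lie in $[0,r-1]$. Hence $|U_l|=(b/c)^l|U_0|$, and
$$|U|\le(1+b/c)^r|U_0|\le(k/c)^r|U_0|.$$

Let $\xi$ be the function equal to $(c/b)^{l/2}\sin\frac{(l+1)\pi}{r+1}$ on $U_l$, and to zero outside $U$. Then $\xi\ge0$ and $A\xi\ge\rho\xi$ entrywise. Rescale $\xi$ so that its maximum is $1$, attained at a vertex $o$. Put $\xi_t=(A_t\xi)(o)$. Then $\xi_0=1$, $\xi_1\ge\rho$, and
$$c_{t+1}\xi_{t+1}\ge(\rho-a_t)\xi_t-b_{t-1}\xi_{t-1}\qquad(1\le t<T).$$
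By interlacing, $v_t(\rho)>0$ for $t\le T$. Comparing with (3), with all polynomials evaluated at $\rho$, gives
$$c_{t+1}(\xi_{t+1}v_t-\xi_tv_{t+1})\ge b_{t-1}(\xi_tv_{t-1}-\xi_{t-1}v_t).$$
By induction, $\xi_t/v_t(\rho)$ is nondecreasing for $t\le T$. Therefore $|U|\ge\xi_T\ge v_T(\rho)$. The same holds for $W$, so
$$|U_0|,\ |W_0|\ \ge\ \mu:=(c/k)^rv_T(\rho).$$

*Step 3: the resolvent.* Put $\eta=\operatorname{Im}z$ and $G=(zI-A)^{-1}$, so $\|G\|\le1/\eta$. The sum of the entries of $G$ over a rectangle has absolute value at most
$$\frac{\sqrt{|U_0||W_0|}}{\eta}\le\frac{|U_0||W_0|}{\mu\eta}.$$
Summing over the partition gives $|\operatorname{tr}(A_jG)|\le|\Omega|/(\mu\eta)$.

On the other hand, $(v_j(z)I-A_j)G$ is a polynomial in $A$ of degree less than $j$, so its entries vanish on $\Omega$. Consequently
$$v_j(z)\operatorname{tr}(A_jG)=\operatorname{tr}(A_j^2G)=\sum_\theta\frac{v_j(\theta)^2}{z-\theta},$$
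where $\theta$ runs over the eigenvalues of $A$ with multiplicity. We have $\sum_\theta v_j(\theta)^2=|\Omega|$ and $-\operatorname{Im}(z-\theta)^{-1}\ge\eta/(3k)^2$. It follows that
$$\frac{|\Omega|\,\eta}{(3k)^2}\le|v_j(z)|\,\frac{|\Omega|}{\mu\eta},$$
which is the assertion. ∎

We apply this at a point $z$ where $|v_T(z)|$ is much smaller than $v_T(\rho)$.

**Lemma 3.2.** *Let $0<\Delta\le\rho\le k$, and let $p$ be a real polynomial of degree $T\geq1$ with all its zeros in $I=[-k,\rho-\Delta]$. There is $z$ with $|z|\le2k$ and $\operatorname{Im}z\ge\Delta/(5T)$ such that*
$$|p(z)|\le\exp\!\Big(1-\tfrac12T\sqrt{\Delta/k}\Big)\,|p(\rho)|.$$

*Proof.* Write $I=[x_0-\lambda,x_0+\lambda]$, so that $k\le2\lambda\le2k$ and $|x_0|+\lambda=k$. Put $\phi(\zeta)=x_0+\frac\lambda2(\zeta+\zeta^{-1})$, and define $\alpha>0$ by $\phi(e^{2\alpha})=\rho$. Then $\Delta=2\lambda\sinh^2\alpha$. Hence $\sinh\alpha\le1$ and $\alpha\ge\frac12\sqrt{\Delta/k}$.

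The function $\zeta^{-T}p(\phi(\zeta))$ is holomorphic and nonzero on $|\zeta|>1$, including at $\infty$. By the minimum modulus principle there is $z_0=\phi(\zeta)$, with $|\zeta|=e^\alpha$, such that $|p(z_0)|\le e^{-\alpha T}|p(\rho)|$. We may assume $\operatorname{Im}z_0\ge0$.

The point $z_0$ lies on the ellipse whose foci are the ends of $I$ and whose semi-major axis is $\lambda\cosh\alpha$. Moreover
$$\lambda(\cosh\alpha-1)=\frac{\Delta}{2\cosh\alpha+2}\in[\Delta/5,\Delta/4].$$
So $z_0$ has distance at least $\Delta/5$ from $I$, and $|z_0|\le k+\Delta/4$. Take $z=z_0+\sqrt{-1}\,\Delta/(5T)$. Then $|p(z)|\le(1+1/T)^T|p(z_0)|$. ∎

**Corollary 3.3.** *Suppose $2\le T\le\min(i,M+1)$ and $\rho\ge R_{T-1}+\Delta$, where $\Delta\ge1/14$. Then*
$$T\sqrt{\Delta/k}=O\Big((i-T+r)\log\frac{4k}{c_T}+\log(kT)\Big).$$

*Proof.* By Lemma 2.4(a), Lemma 3.2 applies to $v_T$. It gives $z$ with $\operatorname{Im}z\ge1/(70T)$. By (4),
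$$|v_{i+1}(z)|\le70kT\,(4k/c_T)^{i+1-T}|v_T(z)|.$$
Substitute this and the bound of Lemma 3.2 into Proposition 3.1. Cancel $v_T(\rho)$, use $c\ge c_T$, and take logarithms. ∎

## 4. Proof of Theorem 2

**Lemma 4.1.** *There is an absolute positive integer $K_0$ with the following property. Let $I_1,\dots,I_p$ be consecutive runs in $[1,M]$, the first starting at $T\ge K_0k$. Suppose that $b_{T-1}\ge2c_{T-1}$, that $c_j\le2c_T$ on these runs, and that $p\le\beta:=\sqrt{kc_T}$. Then their total length is at most $62\beta$.*

*Proof.* It suffices to prove $|I_m|\le31\sqrt{\beta/m}$ for all $m\le p$. Suppose that $m$ is the least counterexample, and let $I_m$ start at $i$. Put
$$r=\big\lceil14\sqrt{\beta/m}\,\big\rceil\le15\sqrt{\beta/m}.$$
Then $[i,i+2r]\subseteq I_m$, and minimality gives $i-T+r\le77\sqrt{\beta m}$.

Lemma 2.4(b) gives $R_i\ge R_{T-1}+m/7$. Since $\sqrt{b_ic_i}\le\sqrt2\,\beta$, (5) gives $R_i-\rho\le14\beta/r^2\le m/14$. So Corollary 3.3 applies with $\Delta=m/14$. Now
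$$\sqrt\beta\,\log\frac{4k}{c_T}=\sqrt k\,\Big(\frac{c_T}k\Big)^{1/4}\log\frac{4k}{c_T}=O(\sqrt k).$$
Hence $T\sqrt{m/k}=O(\sqrt{km}+\log T)$, which implies $T=O(k)$. This is a contradiction if $K_0$ is large enough. ∎

**Lemma 4.2.** *If $[T,N]$ is a union of runs, $T\ge K_0k$ and $b_N\ge2c_N$, then*
$$N-T+1=O\big(q-b_N+\sqrt{kc_N}\big).$$

*Proof.* For each $l\geq0$ with $2^l\le c_N$, let $p_l$ be the number of runs in $[T,N]$ with $2^l\le c_j<2^{l+1}$. Put $\beta_l=\lfloor\sqrt{2^lk}\rfloor$. Split these runs into at most $1+p_l/\beta_l$ groups, each consisting of at most $\beta_l$ consecutive runs.

By Lemma 4.1, each group has total length $O(\beta_l)$. So these $p_l$ runs have total length $O(p_l+\beta_l)$. Sum over $l$, using $\sum_lp_l\le q-b_N+c_N$. ∎

**Proposition 4.3.** $M\le h+O(k)$.

*Proof.* Let $N$ be the last index in $[1,s]$ with $b_N\ge2c_N$. If $N<K_0k$, then either $M=N$ or Lemma 2.3 applies with $e=N+1$. In both cases $M=O(k)$.

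Suppose $N\ge K_0k$. By Lemma 2.2, the run containing $K_0k$ ends at an index at most $\max(h,4K_0k)$. Lemma 4.2 then gives $N\le h+O(k)$.

For $j\in[N+1,M]$ we have $c_{N+1}\le c_j\le b_j<2c_{N+1}$. So this interval, if nonempty, consists of at most $c_{N+1}$ runs. Lemma 4.1 with $T=N+1$ gives $M-N\le62k$. ∎

Theorem 2 follows from Proposition 4.3 and (2).

## 5. Distance-regular graphs with a long head

In Sections 5 and 6, $\Gamma$ is distance-regular and $s=D\ge3$. We recall some standard facts [6, §4.1]. The $D+1$ distinct eigenvalues of $\Gamma$ are the eigenvalues of $J=J_{D+1}$. Write $m(\theta)$ for the multiplicity of $\theta$, and $k_j=v_j(k)$ for the size of a sphere of radius $j$, so that $k_{j+1}/k_j=b_j/c_{j+1}$. The projection $E$ onto the $\theta$-eigenspace has entry $m(\theta)v_j(\theta)/(nk_j)$ at pairs at distance $j$, and
$$\frac n{m(\theta)}=\sum_{j=0}^D\frac{v_j(\theta)^2}{k_j}. \tag{7}$$

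For $1\le j<D$ we have $b_j,c_j\in[1,q]$. The *tail* is the set of indices with triple $(q,a_1,1)$. It is either empty or a run ending at $D-1$. For $1\le j<D$, put
$$\delta_j=q-1-|b_j-c_j|.$$
This nonnegative integer vanishes exactly on the head and the tail. Lemma 2.4(b) gives
$$R_j\ge R_1+\delta_j/7. \tag{8}$$
Let $L$ be the number of indices in $[0,D]$ that lie in neither the head nor the tail. Note that $L\geq2$.

**Proposition 5.1.** *There is an absolute constant $K_1$ such that, if $h\ge K_1k$, then $D+1\le3h$ and $L=O(k^{4/5}+\log h)$.*

*Proof.* Take $K_1\ge K_0$ large. Then $c_2=1$, so $q\ge k/2$ by (1). Since $k_{j+1}\le k_j$ for $j>M$, we have $n\le(D+1)kq^M$. By Proposition 4.3 and (2), for large $K_1$,
$$D+1\le3h,\qquad n\le q^{1.01h}.$$

*Step 1: the second largest eigenvalue $\theta$ is at most $a_1+2q^{4/5}$.* We may assume $\theta>a_1+2\sqrt q$. Write $\theta=a_1+\lambda+q/\lambda$ with $\sqrt q<\lambda<q$. Then $v_1(\theta)\ge\lambda$. Also $v_2(\theta)\ge\lambda v_1(\theta)$, because $q\theta/\lambda\ge k$. By (3) and induction, $v_j(\theta)\ge\lambda v_{j-1}(\theta)$ for $j\le h$. Hence $v_h(\theta)\ge\lambda^h$.

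Next we use Terwilliger's tree argument [14]. Fix a vertex $o$ and put $p=\lfloor h/2\rfloor-1$. For each $y$ at distance $p$ from $o$, choose distinct $y',y''\in B(o,y)$. The vectors $E(\mathbf e_{y'}-\mathbf e_{y''})$ are nonzero, since $v_1(\theta)<k_1$ and $v_2(\theta)<k_2$.

These vectors are pairwise orthogonal. Indeed, let $x\ne y$ be at distance $p$ from $o$, and let $w\in B(o,x)$. Along the geodesic from $o$ through $x$ to $w$, the distance to $y$ stays in $[1,h-1]$. Lemma 2.1(a) therefore gives $d(w,y')=d(w,y)+1=d(w,y'')$.

Thus $m(\theta)\ge k_p\ge q^{h/2-2}$. By (7),
$$\lambda^{2h}\le k_h\,n/m(\theta)\le q^{1.51h+3}\le q^{1.6h}.$$
So $\lambda\le q^{4/5}$, as required.

In Steps 2 and 3 we assume $k\ge k_0$, a sufficiently large absolute constant.

*Step 2: the shape of the intersection array.* Put $\sigma_j=\sqrt{b_j}-\sqrt{c_j}$. This sequence is nonincreasing, so
$$Z=\{j\in[1,D-1]:\sigma_j^2<q-3q^{4/5}\}$$
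is an interval. For any real vector $f$,
$$f^{\mathsf T}(kI-J)f=\sum_{j=0}^{D-1}\big(\sqrt{b_j}f_j-\sqrt{c_{j+1}}f_{j+1}\big)^2.$$
Also $\sigma_{j+1}\le\sqrt{b_j}-\sqrt{c_{j+1}}\le\sigma_j$. Hence the indicator vector of $w$ consecutive indices of $Z$ has Rayleigh quotient at most $q-3q^{4/5}+2k/w$ for $kI-J$. By Step 1, this is less than $k-\theta$ when $w\ge2k/q^{4/5}$.

Two such intervals separated by an index would give $J$ two eigenvalues larger than $\theta$. Therefore $|Z|=O(k^{1/5})$.

For $j\in[1,D-1]\setminus Z$ we have
$$q-3q^{4/5}\le\max(b_j,c_j)\le q,\qquad\min(b_j,c_j)\le9q^{3/5}. \tag{9}$$
Write $[1,D-1]=[1,N]\sqcup Z\sqcup[N',D-1]$, with $\sigma_j>0$ on the first interval and $\sigma_j<0$ on the last, which may be empty. Here $N\ge h$ and $N'=N+|Z|+1$. By (9) and Lemma 4.2, $N-h=O(k^{4/5})$. Thus
$$N'-h=O(k^{4/5}). \tag{10}$$

*Step 3: the runs in $[N',D-1]$.* On this interval, (9) shows that $|a_j-a_1|$, $\sqrt{b_jc_j}$ and $\delta_j$ are all $O(k^{4/5})$. Consider a run in it other than the tail, with triple $(c,a,b)$ and $\delta_j=\delta\ge1$. Put
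$$r=\big\lceil12(bc)^{1/4}\delta^{-1/2}\big\rceil=O(k^{2/5}\delta^{-1/2}).$$
Suppose that $[i,i+2r]$ lies in this run. By (5) and (8), $\rho\ge R_1+1/14$.

Put $T=h+1$ and $z=\rho+\sqrt{-1}/(14T)$. The zeros of $v_T$ are at most $R_h=R_1$, so $|v_T(z)|\le e\,v_T(\rho)$. For $N'<j\le i$,
$$\frac{|z-a_j|+b_{j-1}}{c_{j+1}}=O(k^{-1/5}),$$
and this is at most $k^{-1/6}$ since $k\ge k_0$. By (4), in this range $V_j$ is nonincreasing and drops by a factor of at least $k^{1/6}$ every two steps. For $T\le j\le N'$ we use $V_{j+1}\le4kV_j$. Proposition 3.1 now gives
$$1\le(kT)^{O(1)}\,(4k)^{N'-h+r}\,k^{-(i-N'-1)/12}.$$
By (10), $i-h=O(k^{4/5}+\log h)$.

So all but the last $2r$ indices of this run are at most $h+O(k^{4/5}+\log h)$. Distinct runs in $[N',D-1]$ have distinct values of $\delta$. Therefore
$$L=O\Big(k^{4/5}+\log h+\sum_{1\le\delta\le O(k^{4/5})}k^{2/5}\delta^{-1/2}\Big)=O(k^{4/5}+\log h).$$

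*Step 4: the case $k<k_0$.* Put $r=\lceil12\sqrt k\,\rceil$ and $T=h+1$. Suppose that some run in $[T,D-1]$ other than the tail has length greater than $2r$. The first such run starts at an index $i\le T+4kr$. By (5) and (8), Corollary 3.3 applies with $\Delta=1/14$. It bounds $T$ in terms of $k_0$, which is impossible after enlarging $K_1$. Hence $L\le4kr+2=O(1)$. ∎

## 6. The arithmetic step and the proof of Theorem 1

Bang, Koolen and Moulton [3] proved that, for each $k$, there is $\varepsilon(k)>0$ such that only finitely many distance-regular graphs of valency $k$ have $L\le\varepsilon(k)h$. We need a version that is uniform in $k$. We combine the classical fact that conjugate eigenvalues have equal multiplicities with the discriminant method of Schur and Fekete.

**Proposition 6.1.** *If $D+1\le3h$, then $h=O(L\log k)$.*

*Proof.* We may assume that $h$ is large, so (1) holds. For an eigenvalue $\theta$, put $y_\theta=(\theta-a_1)/\sqrt q$.

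*Step 1: an estimate for multiplicities.* The matrix $A+\tau I$ is the Gram matrix of the incidence vectors of vertices with maximal cliques. So every eigenvalue is at least $-\tau$. Put $t=\tau-1$ and $Q(x)=(x-k)(x+\tau)$, and define the nonnegative weights
$$\nu(\theta)=-\frac{m(\theta)Q(\theta)}{nkt}.$$

Let $P_0=1$, $P_1=y$ and $P_{j+1}=yP_j-P_{j-1}$. Put $F_j(x)=q^{j/2}P_j((x-a_1)/\sqrt q)$, a monic polynomial of degree $j$. Put $\tilde v_0=k/q$, and $\tilde v_j=v_j$ for $j\geq1$. Then $(x-a_1)\tilde v_j=\tilde v_{j+1}+q\tilde v_{j-1}$ for $1\le j<h$, and
$$QF_j=\tilde v_{j+2}+(t-q)\tilde v_{j+1}-qt\,\tilde v_j\qquad(0\le j\le h-2).$$
Indeed, the cases $j=0,1$ follow by expansion using (1), and both sides satisfy the same recurrence.

For $l\le j\le h$, the trace of $\tilde v_j(A)F_l(A)$ is $0$ if $l<j$, and is $nkq^{j-1}$ if $l=j$. Consequently, for $0\le j,l\le h-2$,
$$\sum_\theta\nu(\theta)P_j(y_\theta)P_l(y_\theta)=\begin{cases}1&j=l,\\0&j\ne l,\end{cases} \tag{11}$$
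where the sum is over distinct eigenvalues. With $H=h-1$, Bessel's inequality gives $\nu(\theta)\sum_{j<H}P_j(y_\theta)^2\le1$.

If $|y|=2\cos\vartheta$ with $0\le\vartheta\le\pi/2$, then
$$\sum_{j<H}P_j(y)^2=\sum_{j=1}^H\frac{\sin^2j\vartheta}{\sin^2\vartheta},$$
interpreted as a limit at $\vartheta=0$. If $\sin\vartheta\ge2/H$, the numerators sum to at least $H/2-1/(2\sin\vartheta)\ge H/4$. Otherwise $\vartheta\le\pi/H$, and each term with $j\le H/2$ is at least $(2j/\pi)^2$. Hence
$$\nu(\theta)=O\Big(\frac{4-y_\theta^2}h+\frac1{h^3}\Big)\qquad\text{when }|y_\theta|\le2. \tag{12}$$

*Step 2: a large Galois-invariant set that avoids an interval.* By (11), $\sum\nu(\theta)=\sum\nu(\theta)y_\theta^2=1$. So the eigenvalues with $|y_\theta|\le3/2$ have total weight at least $5/9$. There are at most $3h$ eigenvalues, so the set
$$X_0=\{\theta:|y_\theta|\le3/2,\ \nu(\theta)\ge1/(12h)\}$$
has weight at least $5/9-1/4$. By (12), $|X_0|\gg h$.

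Let $X$ be the set of all algebraic conjugates of elements of $X_0$. These are eigenvalues, and conjugates have equal multiplicities. We have
$$-Q(\theta)=q(\alpha-y_\theta)(\beta+y_\theta),\qquad \alpha=\frac{q+1}{\sqrt q}>2.1,\quad\beta=\frac{a_1+1+t}{\sqrt q}\ge2.$$
So $-Q(\theta)/(q\alpha\beta)$ lies between two positive absolute constants when $-3/2\le y_\theta\le2$. It follows that $\nu(\theta)\gg1/h$ for all $\theta\in X$ with $0\le y_\theta\le2$. By (12), there is an absolute constant $\varepsilon\in(0,1)$ such that
$$y_\theta\notin(2-4\varepsilon,\,2]\qquad\text{for all }\theta\in X. \tag{13}$$

*Step 3: a lower bound for the discriminant.* Let $\Pi$ be the product of $y_\theta-y_{\theta'}$ over all pairs $\theta>\theta'$ in $X$. The numbers $y_\theta$ are the eigenvalues of $Y=(J-a_1I)/\sqrt q$.

Call $j$ *ordinary* if $j-1,j,j+1$ all lie in the head or all lie in the tail. At most $L'=L+4$ indices are not ordinary. An ordinary row of $Y$ has entries $1,0,1$ around the diagonal, and zeros elsewhere. All entries of $\sqrt q\,Y$ are algebraic integers. So $q^{L'/2}$ times any minor of $Y$ is an algebraic integer.

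For any set $S$ of eigenvalues, $\prod_{\theta\in S}y_\theta$ is an eigenvalue of an exterior power of $Y$. Hence $q^{L'/2}\prod_{\theta\in S}y_\theta$ is an algebraic integer. Each monomial in the expansion of $\Pi$ is a product of at most $|X|$ squarefree monomials. So $q^{L'|X|}\Pi^2$ is an algebraic integer. It is nonzero, and it is rational because $X$ is Galois-invariant. Therefore
$$\log\Pi\ge-O(hL\log k). \tag{14}$$

*Step 4: an upper bound.* The principal submatrix of $Y$ on the ordinary indices is the adjacency matrix of a union of paths. By interlacing, at most $2L'$ of the $y_\theta$ lie outside $[-2,2]$.

Let $p$ be the number of $\theta\in X$ with $|y_\theta|\le2$. Then $p\ge|X|-2L'$. So either $h=O(L)$ and we are done, or $p\gg h$, which we now assume.

By (13), these $p$ values $y_\theta$ lie in an interval of length $4(1-\varepsilon)$. The monic Chebyshev polynomial of degree $j$ for this interval is bounded on it by $2(1-\varepsilon)^j$. Writing the Vandermonde determinant of the $p$ values in this basis bounds its absolute value by $p!\,2^p(1-\varepsilon)^{p(p-1)/2}$.

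There are at most $2L'|X|$ other factors in $\Pi$, each at most $2k$. Thus
$$\log\Pi\le-\varepsilon\binom p2+O(h\log h+hL\log k).$$
Comparing with (14) gives $h=O(\log h+L\log k)$, and hence $h=O(L\log k)$. ∎

**Proof of Theorem 1.** We may assume $D\ge3$. If $h\ge K_1k$, Propositions 5.1 and 6.1 give
$$h=O\big((k^{4/5}+\log h)\log k\big).$$
Thus $h=O(k)$ in every case. Theorem 2 gives $D\le2h+O(k)=O(k)$. ∎

## 7. Proof of Theorem 3

A *$t$-arc* is a non-backtracking walk of length $t$. A graph is *locally $t$-arc transitive* if each vertex stabiliser is transitive on the $t$-arcs starting at that vertex. For such a graph with all valencies at least $3$, van Bon and Stellmacher [5] proved $t\le9$. If it is also vertex-transitive, Weiss [17] proved $t\le7$. These results imply:

$(*)$ *A graph of girth at least $5$, minimum valency at least $2$ and maximum valency at least $3$ is not locally $16$-arc transitive.*

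Indeed, a counterexample would be edge-transitive and, by [5], would have a vertex of valency $2$. It would then be the subdivision of a vertex-transitive, $8$-arc transitive graph of valency at least $3$, contrary to [17].

Let $\Gamma$ be locally $s$-distance transitive with maximum valency $k\geq 3$. We may assume $s\ge16$. By [10, §2], $\Gamma$ is edge-transitive, and it is vertex-transitive unless it is bipartite.

**The non-bipartite case.** Here $\Gamma$ is $s$-distance-regular, so by Theorem 2 it suffices to show $h\le8$. Suppose $h\ge9$, and let $\Sigma$ be the incidence graph of the vertices and maximal cliques of $\Gamma$. It has girth at least $6$ and valencies $\tau$ and $a_1+2$. By (1), it satisfies the hypotheses of $(*)$.

An $18$-arc of $\Sigma$ starting at a vertex of $\Gamma$ corresponds to a walk $x_0,\dots,x_9$ in $\Gamma$ with $x_{j+1}\in B(x_{j-1},x_j)$. Since $b_j=b_1$ for $1\le j\le 9$, induction gives $B(x_{j-1},x_j)=B(x_0,x_j)$. So the walk is a geodesic. It is the only geodesic between its ends, because $c_9=1$.

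Hence $\operatorname{Aut}\Gamma$ is transitive on these $18$-arcs. Every $16$-arc of $\Sigma$ occurs in one of them, starting at its first or second vertex. So $\Sigma$ is locally $16$-arc transitive, contrary to $(*)$.

**The bipartite case.** We argue in the spirit of Terwilliger [15]. The graph is not a star, so each vertex $x$ has valency $k_x\ge2$. Let the girth be $2t$. If $t>16$, then $16$-arcs are unique geodesics and $\Gamma$ is locally $16$-arc transitive. Hence $t\le16$ by $(*)$.

Let $d(x,y)=t-1$. The sets $B(y,x)$ and $B(x,y)$ have sizes $k_x-1$ and $k_y-1$. Join $x'\in B(y,x)$ to $y'\in B(x,y)$ when $d(x',y')=t-1$. The degree of $x'$ is $|C(x',y)|-1$. This is independent of $x'$, because the stabiliser of $y$ is transitive on the vertices at distance $t$ from $y$. It is positive, because $y$ lies on a shortest cycle. The same holds for $y'$. So this auxiliary bipartite graph is biregular with positive degrees.

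Suppose now that $x$ lies on a geodesic from a vertex $u$ to $y$. Then $C(u,x)\subseteq B(y,x)$. All auxiliary neighbours of $C(u,x)$ lie in $C(u,y)$, as does the single vertex of $C(x,y)$. Hence
$$\frac{|C(u,y)|}{k_y-1}\ge\frac{|C(u,x)|}{k_x-1}+\frac1k.$$
These ratios lie in $[0,2]$, and they increase by at least $1/k$ every $t-1$ steps along any geodesic from $u$. So the diameter, and therefore $s$, is at most $15(2k+1)$. ∎
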